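\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\g}{\mathfrak g}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}

\begin{document}
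\begin{center}
{\Large\bf Global Attraction and Hidden Symmetries\\[2mm]
for 3D Klein-Gordon Systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We determine the global attractor of a generic 3D Klein-Gordon system whose localized nonlinearity is invariant under an arbitrary compact Lie group $G$. It consists of orbits $e^{tA}\phi(x)$, but $A$ need not belong to the Lie algebra of $G$. This gives a necessary and sufficient algebraic condition for the attraction to stationary $G$-orbits conjectured by Komech. The condition holds for abelian groups and for $O(N)$, while for $SU(2)\times U(1)\times U(1)$ the conjecture fails on an open set of equations. We also prove the conjectured attraction for the group $SO(3)$ of space rotations. All results concern arbitrary finite energy solutions.
\end{abstract}

\section{Introduction}
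This paper concerns the long-time behaviour of all finite energy solutions to the system
\begin{equation}\label{KG}
\ddot\psi(x,t)=\Delta\psi(x,t)-m^2\psi(x,t)-U'(x,\psi(x,t)),\qquad x\in\R^3,\quad m>0.
\end{equation}
Here $\psi(x,t)\in\R^N$, and the prime denotes the gradient in $\psi$. We fix a closed subgroup $G\subset O(N)$ with Lie algebra $\g$, and require that $U(x,g\psi)=U(x,\psi)$ for $g\in G$. We write $\Psi=(\psi,\dot\psi)$ and use the weighted energy spaces of \cite{KK10},
$$
\cF_\sigma=H^1_\sigma\oplus H^0_\sigma,\qquad
\Vert\psi\Vert_{H^s_\sigma}=\Vert\langle x\rangle^\sigma\langle\nabla\rangle^s\psi\Vert_{L^2}.
$$

The potential has the form $U=U_*+u$. The term $U_*$ is fixed. It is smooth, $G$-invariant and bounded below, it vanishes for $|x|\ge a_*$ with some $a_*<1$, and
\begin{equation}\label{growth}
|\pa_x^\alpha\pa_\psi^\beta U_*(x,\psi)|\le C\langle\psi\rangle^{4-|\beta|},\qquad|\alpha|+|\beta|\le2.
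\end{equation}
An example is $V(x)|\psi|^2+\chi(x)|\psi|^4$ with $|V|\le C\chi$. The term $u$ runs over the Fr\'echet space $\cP$ of smooth $G$-invariant functions which vanish for $|x|\ge1$ and are bounded together with all derivatives. A property holds for {\it generic} $u$ if it holds on a countable intersection of open dense sets.

The map $\psi\mapsto U'(x,\psi)$ is locally Lipschitz from $H^1$ to $L^2$, and the energy is conserved. Hence every initial state in $\cF_0$ defines a global solution which is bounded in $\cF_0$.

\begin{defin}
An omega-limit trajectory of a solution $\Psi$ is a limit of shifts $\Psi(s_n+t)$ with $s_n\to+\infty$ or $s_n\to-\infty$. The limit is taken in $\cF_{-\sigma}$ for all $\sigma>0$, uniformly for bounded $t$.
\end{defin}

Komech conjectured that for a generic $G$-invariant Hamiltonian equation, each finite energy solution has asymptotics $\Psi(t)\sim e^{tB_\pm}\Psi_\pm$ as $t\to\pm\infty$, with $B_\pm\in\g$; see \cite{K16,KK20} and \cite[Conjecture A]{CKK}. Solutions $e^{tB}\phi(x)$ with $B\in\g$ are called {\it stationary $G$-orbits}. We study the following consequence of these asymptotics, which is the form proved for model Klein-Gordon equations:
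\begin{equation}\label{conj}
\mbox{\it every omega-limit trajectory is a stationary $G$-orbit.}
\end{equation}
For a nonabelian group, a wider class of orbits turns out to be necessary.

\begin{defin}\label{adm}
Let $W\subset\R^N$ be a linear subspace and $A$ a real skew-symmetric $N\times N$ matrix. The pair $(W,A)$ is admissible if
\begin{equation}\label{pair}
I'(w)\in W,\qquad A^2w\in W,\qquad e^{tA}w\in Gw
\end{equation}
for all $w\in W$, $t\in\R$ and all $G$-invariant polynomials $I$. It is hidden if, in addition, there is no $B\in\g$ such that $e^{tA}=e^{tB}$ on $W$ for all $t$.

A generalized stationary orbit is a solution of (\ref{KG}) of the form $e^{tA}\phi(x)$, where $(W,A)$ is admissible and $\phi\in H^1(\R^3,W)$.
\end{defin}

On such an orbit all local invariant observables $I(\psi(x,t))$ are independent of time. However, the element of $G$ which takes $\psi(x,0)$ to $\psi(x,t)$ may depend on $x$. We prove three results.
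\medskip

\noindent{\bf A.} For every compact $G$ and generic $u\in\cP$, the omega-limit trajectories are exactly the generalized stationary orbits (Theorem \ref{main}). In particular, if $\cS$ is the set of their Cauchy data, then each finite energy solution satisfies
\begin{equation}\label{attr}
{\rm dist}_{\cF_{-\sigma}}(\Psi(t),\cS)\to0,\qquad t\to\pm\infty,\quad\sigma>0.
\end{equation}

\noindent{\bf B.} Property (\ref{conj}) holds for generic $u\in\cP$ if and only if there are no hidden pairs. Otherwise it fails on a nonempty open set (Corollary \ref{crit}). There are no hidden pairs for abelian groups, for $O(n)$ acting on several vectors, and for $U(n)$ acting on two or more vectors. A hidden pair exists for $SU(2)\times U(1)\times U(1)$ acting on two doublets, and no larger linear symmetry group of this class of equations accounts for it (Proposition \ref{ex}).
\medskip

\noindent{\bf C.} Suppose that $U$ depends on $x$ only through $|x|$, so that (\ref{KG}) is also $SO(3)$-invariant, and that $\g$ is abelian. Then (\ref{conj}) holds for generic $u$ of this type, with no symmetry assumption on the solution (Theorem \ref{rot}). Thus the rotating waves which the conjecture allows for $SO(3)$ do not occur generically, unless the rotation acts on them as an internal symmetry.
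\medskip

We obtain attraction to a set of orbits, and do not prove that a solution selects a single orbit. The generic sets are not shown to be open. Translation invariant equations are not covered. The counterexample in {\bf B} concerns the class (\ref{KG}) of local interactions.
\medskip

We now describe earlier work. The weighted energy decay for linear Klein-Gordon equations was proved in \cite{IKV} for the free case, and by Komech and Kopylova \cite{KK10} for generic potentials, with a view to nonlinear problems. The relaxation of small nonlinear waves in the presence of bound states was established in \cite{SW,BC}. For large data, Tao \cite{Tao} constructed a compact attractor for Schr\"odinger equations in high dimensions, without identifying its elements. The soliton resolution is known for the radial energy-critical wave equation \cite{DKM}, where there is no mass. With a mass one has to exclude breathers, which is delicate even at small amplitude \cite{GGSZ}.

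For massive fields, the published proofs of (\ref{conj}) that we know treat the group $U(1)$ and nonlinearities acting through finitely many degrees of freedom. These are point oscillators \cite{KK07,Kop17} and mean field interactions \cite{KK09}. The proofs show that omega-limit trajectories have compact time spectrum, and then apply the Titchmarsh theorem. Comech \cite{C19} extended the second step to distributed nonlinearities. The cases of nonabelian groups and of $SO(3)$ are posed in \cite{KK20,CKK}. The closest precedent for {\bf B} is the family of bi-frequency waves of the Soler model studied by Boussa\"\i d and Comech \cite{BoC}, whose symmetry need not be a symmetry of the Lagrangian. We borrow the term hidden symmetry from bifurcation theory \cite{GMS}.
\medskip

Our proofs use the method of omega-limit trajectories \cite{KK07}. By the free decay estimate, these trajectories have neither incoming nor outgoing radiation. Hence their time spectrum lies in $[-m,m]$ outside the support of $U$. We extract further information by three kinds of perturbations.

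I. We add tiny isolated nonlinear inclusions. A small nonradiating source must nearly vanish, as observed by Bl\aa sten and Liu \cite{BL}. Therefore an inclusion acts like a point oscillator, and forces all invariants $I(\psi)$ to be constant in time. For abelian $G$ this identifies the trajectory, but for nonabelian $G$ it does not.

II. The main new step shows that all polynomial relations among the values of the field follow from linear ones. We continue the field around an inclusion along a complex circle. This reverses the sign of the scattered wave and preserves every polynomial relation. Comparing the two branches, we find that the derivatives of a relation are again relations. The linear map $e^{tA}$ arises from this fact.

III. Rotation invariance forbids such inclusions. In that case we use thin spherical shells which oscillate rapidly in $\psi$, and test the equation with evanescent waves and Gaussian beams.
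\medskip

Section \ref{s2} treats radiationless solutions. Results {\bf A}, {\bf C} and {\bf B} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5} respectively. Appendix \ref{aA} contains a unique continuation lemma, and Appendix \ref{aB} a lemma on abelian groups.

\section{Radiationless solutions}\label{s2}
\subsection{Omega-limit trajectories}
Let $\cU_0(t)$ be the dynamical group of (\ref{KG}) with $U=0$. It is bounded in $\cF_0$, and by \cite[Proposition 2.1]{KK10},
\begin{equation}\label{decay}
\Vert\cU_0(t)\Phi\Vert_{\cF_{-2}}\le C\langle t\rangle^{-3/2}\Vert\Phi\Vert_{\cF_2},\qquad t\in\R.
\end{equation}
By density, $\cU_0(t)\Phi\to0$ in $\cF_{-2}$ as $|t|\to\infty$ for every $\Phi\in\cF_0$.

Put $\D=\{x:|x|\le1\}$ and $\Box=\pa_t^2-\Delta$. For a solution of (\ref{KG}) let $f=-U'(x,\psi)$ and $F=(0,f)$. The function $f(t)$ is supported in $\D$ and bounded in $L^2$.

\begin{defin}
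A finite energy solution is radiationless if for all $t\in\R$
\begin{equation}\label{rl}
\Psi(t)=\int_{-\infty}^t\cU_0(t-\tau)F(\tau)\,d\tau=-\int_t^\infty\cU_0(t-\tau)F(\tau)\,d\tau .
\end{equation}
The integrals converge in $\cF_{-2}$ by (\ref{decay}). We denote by $\cN_E(u)$ the set of radiationless solutions for $U=U_*+u$ such that $\sup_t\Vert\Psi(t)\Vert_{\cF_0}\le E$.
\end{defin}

\begin{pro}\label{comp}
i) For each finite energy solution, every sequence $s_n\to\pm\infty$ has a subsequence which defines an omega-limit trajectory. All such trajectories are radiationless solutions.
\\
ii) Each $\psi\in\cN_E(u)$ is smooth. Its derivatives of order at most $k$ are bounded for $|x|\le R$, $t\in\R$, in terms of $k$, $R$, $E$ and finitely many seminorms of $u$.
\\
iii) If $u_n\to u$ in $\cP$ and $\psi_n\in\cN_E(u_n)$, then a subsequence converges in $C^\infty(\R^4)$ to an element of $\cN_E(u)$.
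\end{pro}
\begin{proof}
{\it Step i)} Consider solutions with $\sup_t\Vert\Psi(t)\Vert_{\cF_0}\le E$, and with $u$ bounded in $C^2$. Then $\Box\psi$ is bounded in $L^2$. The Strichartz estimate for the 3D wave equation \cite{GV} bounds the $L^4_tL^{12}_x$ norm by the initial energy norm and the $L^1_tL^2_x$ norm of the source. Hence
\begin{equation}\label{str}
\int_t^{t+1}\Vert\psi(\tau)\Vert_{L^{12}}^4\,d\tau\le C,\qquad t\in\R.
\end{equation}
By (\ref{growth}) and the H\"older inequality,
\begin{equation}\label{lip}
\Vert U'(x,\psi_1)-U'(x,\psi_2)\Vert_{L^2}\le C\big(1+\Vert\psi_1\Vert^2_{L^{12}}+\Vert\psi_2\Vert^2_{L^{12}}\big)\Vert\psi_1-\psi_2\Vert_{L^3(\D)}.
\end{equation}
Let $\Psi_n$ be such solutions for $u_n\to u$. By the Rellich and Arzel\`a-Ascoli theorems, along a subsequence $\Psi_n(t)\to\Psi(t)$ weakly in $\cF_0$ for each $t$, and $\psi_n(t)\to\psi(t)$ in $L^3(\D)$ locally uniformly in $t$. Then (\ref{str}) and (\ref{lip}) give
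\begin{equation}\label{Fn}
F_n\to F\quad\mbox{in }L^1_{\rm loc}(\R,\cF_2),\qquad\sup_{n,t}\Vert F_n(t)\Vert_{\cF_2}<\infty.
\end{equation}
The Duhamel formula shows that $\Psi$ is a finite energy solution.

{\it Step ii)} Let $\Psi$ be any solution, and let $\Phi$ be a weak limit point of $\cU_0(-T)\Psi(T)$ as $T\to\infty$. Then
$$
\Psi(t)=\cU_0(t)\Psi(0)+\int_0^t\cU_0(t-\tau)F(\tau)d\tau=\cU_0(t)\Phi-\int_t^\infty\cU_0(t-\tau)F(\tau)d\tau.
$$
Apply Step i) to $\Psi(s_n+t)$ with $s_n\to\infty$. The free terms tend to zero in $\cF_{-2}$. The integrals converge in $\cF_{-2}$ by (\ref{decay}) and (\ref{Fn}), uniformly for bounded $t$. So the limit satisfies (\ref{rl}). The bound in $\cF_0$ extends the convergence to all $\cF_{-\sigma}$, $\sigma>0$. The case $s_n\to-\infty$ follows by time reversal, and i) is proved.

{\it Step iii)} Let $\psi\in\cN_E(u)$. For $|h|\le1$ put $\de_h\psi=\psi(x+h,t)-\psi(x,t)$ and $\mu=\sup_t\Vert\de_h\Psi(t)\Vert_{\cF_{-2}}$. The operator $\de_h$ commutes with $\cU_0(t)$. By (\ref{decay})--(\ref{lip}) and interpolation between $L^2$ and $L^6$,
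$$
\mu\le C|h|+C\sup_t\Vert\de_h\psi(t)\Vert_{L^3(\D)}\le C|h|+C|h|^{1/2}\mu^{1/2}.
$$
Thus $\mu\le C|h|$, and $\Psi(t)$ is bounded in $H^2_{\rm loc}\oplus H^1_{\rm loc}$. If $\psi(t)$ is bounded in $H^k_{\rm loc}$ with $k\ge2$, then $f(t)$ is bounded in $H^k$. Differentiating (\ref{rl}) in $x$, we then bound $\Psi(t)$ in $H^{k+1}_{\rm loc}\oplus H^k_{\rm loc}$. The time derivatives are estimated from the equation. This proves ii). Assertion iii) follows from ii) and (\ref{Fn}).
\end{proof}

\subsection{Spectral properties}
Let $\cB_\nu$ be the Banach space of bounded functions of $t\in\R$ whose Fourier transform is supported in $[-\nu,\nu]$, with the supremum norm. Its elements extend to entire functions, and
\begin{equation}\label{PW}
|v(t)|\le e^{\nu|{\rm Im}\,t|}\Vert v\Vert_{\cB_\nu},\qquad t\in\C.
\end{equation}
In particular, $L=m^2+\pa_t^2$ is a bounded operator in $\cB_\nu$. The operator function
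\begin{equation}\label{E}
\cE(x)=\frac1{4\pi|x|}\sum_{k=0}^\infty\frac{|x|^{2k}L^k}{(2k)!}
\end{equation}
satisfies $(L-\Delta)\cE=\de(x)$. It will be important that $\cE$ is an {\it odd} function of $|x|$. Below, $\psi(x)$ stands for the function $t\mapsto\psi(x,t)$.

\begin{lemma}\label{hol}
Let $v$ be a smooth $\cB_\nu$-valued solution of $(L-\Delta)v=0$ near the ball $|x|\le3d$. Then $v$ extends holomorphically to $\{z\in\C^3:|z|<d\}$.
\end{lemma}
\begin{proof}
Write Green's formula with the kernel $\cE(x-y)$ over the sphere $|y|=3d$. For $|z|<d$ we have $\big|\sum_j(z_j-y_j)^2-|y|^2\big|<\frac79|y|^2$. So $|x-y|$ extends to a holomorphic function of $z$ without zeros.
\end{proof}

\begin{lemma}\label{spec}
Let $U(x,\cdot)=0$ for $x$ in a connected open set $\Omega\supset\{|x|>1\}$, and let $\psi$ be radiationless. Then $x\mapsto\psi(x)$ is a real analytic map from $\Omega$ to $\cB_m$.
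\end{lemma}
\begin{proof}
Let $\zeta\in C_0^\infty(m,\infty)$ and $v=\zeta(i\pa_t)\psi$. Denote by a tilde the Fourier transform in time, and put $k=\sqrt{\om^2-m^2}$. The transforms of the retarded and advanced kernels in (\ref{rl}) are the two boundary values of the free resolvent \cite[Section 2.2]{KK10}. Hence, for both signs,
$$
\tilde v(x,\om)=\zeta(\om)\int\frac{e^{\pm ik|x-y|}}{4\pi|x-y|}\tilde f(y,\om)\,dy
$$
in the sense of distributions of $\om$. Let $Y$ be a spherical harmonic of degree $l$, and let $r>1$. The addition theorem for the spherical Bessel functions $j_l$, $y_l$ gives
$$
\int_{S^2}\tilde v(rn,\om)Y(n)\,dn=k\big[\pm ij_l(kr)-y_l(kr)\big]\alpha(\om),
$$
where $\alpha(\om)=\zeta(\om)\int j_l(k|y|)Y(y/|y|)\tilde f(y,\om)\,dy$. Subtracting, we get $j_l(kr)\alpha(\om)=0$ for all $r>1$. Near any given $\om>m$ one can choose $r$ with $j_l(kr)\ne0$. So $\alpha=0$, and $v=0$ for $|x|>1$.

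By Lemma \ref{hol}, $v$ is analytic in $\Omega$, and thus vanishes there. Negative frequencies are treated by complex conjugation. Hence $\psi(x)\in\cB_m$ for $x\in\Omega$, and Lemma \ref{hol} applies to $\psi$ itself.
\end{proof}

\section{Equations with internal symmetry}\label{s3}
\subsection{Small inclusions}
Fix a countable set $\cI$ of homogeneous polynomials which spans the space of all $G$-invariant polynomials. These separate the orbits of $G$, since $G$ is compact. For a function $v$ of $t$ we put $\pi_sv=(v(0),v(s))$. A polynomial $Q$ on $\R^{2N}$ is called an {\it $s$-relation} for $\psi$ if
\begin{equation}\label{rel}
Q(\pi_s\psi(x))=0,\qquad|x|>1.
\end{equation}

\begin{pro}\label{gen}
For generic $u\in\cP$ the following holds. Let $\psi$ be radiationless, $I\in\cI$, $s\in\mathbb Q$, and let $Q$ be an $s$-relation for $\psi$. Then for $|x|,|y|>1$,
\begin{eqnarray}
\pa_tI(\psi(x,t))|_{t=0}&=&0,\label{P1}\\
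\nabla Q(\pi_s\psi(x))\cdot\pi_s\psi(y)&=&0,\label{P2}\\
Q(\pi_sI'(\psi(y)))&=&0\quad\mbox{if $Q$ is a linear form}.\label{P3}
\end{eqnarray}
\end{pro}
\begin{proof}
{\it Step i)} Fix one of the three identities. Fix also $I$, $s$, a pair of rational points $x,y$, and an integer $E$. Let $\cZ$ be the set of $u$ for which the left hand side has modulus at least $1/E$ for some $\psi\in\cN_E(u)$ and some $s$-relation $Q$ whose degree and coefficients are bounded by $E$. In the case (\ref{P3}) we take $Q$ linear, and in the case (\ref{P1}) we take $Q=0$.

There are countably many such sets, and they are closed by Proposition \ref{comp} iii). It suffices to prove that $\cZ$ has no interior points.

Suppose the contrary. Each $u\in\cP$ vanishes to infinite order at $|x|=1$, uniformly in $\psi$. So the functions supported in smaller balls are dense in $\cP$. Hence $\cZ$ has an interior point $u_0$ such that $U_*+u_0$ vanishes for $|x|\ge a$, with some $a<1$.

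Choose distinct points $y_j$ in the layer $a<|y|<1$, and polynomials $I_j\in\cI$, so that for each $I\in\cI$ the set $\{y_j:I_j=I\}$ is dense in the layer. Let $\beta_r(x)=r^{-3}\beta(x/r)$, where $\beta\ge0$ is smooth, supported in $\D$, and has integral one. Put
$$
u_{n,r}(x,\psi)=u_0(x,\psi)+e^{-1/r}\sum_{j=1}^n\beta_r(x-y_j)\,\eta(\psi)I_j(\psi).
$$
Here $\eta\in C_0^\infty(\R^N)$ is radial, and equals one near the values taken for $|x|\le1$ by all $\psi\in\cN_E(u)$ with $u$ close to $u_0$. Such $\eta$ exists by Proposition \ref{comp} ii).

Fix $n$. Then $u_{n,r}\to u_0$ in $\cP$ as $r\to0$, so $u_{n,r}\in\cZ$ for small $r$. Let $(\psi_r,Q_r)$ be the corresponding pairs. Along a sequence $r\to0$ they converge to a pair $(\psi,Q)$ with $\psi\in\cN_E(u_0)$, which again satisfies the conditions defining $\cZ$. Lemma \ref{spec} applies to $\psi_r$ in the connected set
$$
\Omega_r=\{x:\ |x|>a,\ \ |x-y_j|>r\ \mbox{ for }j\le n\}.
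$$
By analyticity, $Q_r(\pi_s\psi_r(x))=0$ throughout $\Omega_r$.

In the next two steps we fix $j\le n$, move the origin to $y_j$, and put $g_j=I_j'(\psi(y_j))$. We choose $d>0$ such that, for small $r$, the ball $|x|\le3d$ meets the complement of $\Omega_r$ only in the $j$-th inclusion.

{\it Step ii)} We show that
\begin{equation}\label{gj}
g_j\in\cB_m.
\end{equation}
Let $\zeta\in C_0^\infty(\R\setminus[-m,m])$. In the ball $|x|\le3d$, the function $v=\zeta(i\pa_t)\psi_r$ vanishes for $|x|>r$ and satisfies
$$
(L-\Delta)v=-e^{-1/r}\beta_r\,\zeta(i\pa_t)I_j'(\psi_r).
$$
The operator function $\Sigma(x)=\sum_k|x|^{2k}L^k/(2k+1)!$ solves $(L-\Delta)\Sigma=0$. Applying it to both sides and integrating by parts, we obtain
$$
\int\beta_r(x)\,\Sigma(x)\zeta(i\pa_t)I_j'(\psi_r(x))\,dx=0.
$$
The operator $\Sigma(x)\zeta(i\pa_t)$ is a convolution in $t$ with a Schwartz function which depends continuously on $x$. The $\psi_r$ are uniformly bounded on the ball and converge locally uniformly. So the limit $r\to0$ gives $\zeta(i\pa_t)g_j=0$, which is (\ref{gj}).

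{\it Step iii)} Let $\chi\in C_0^\infty(\R)$ be real, even, and equal to one near $[-m,m]$. In the ball $|x|\le3d$ we split
$$
\chi(i\pa_t)\psi_r=H_r+S_r,\qquad
S_r(x)=-e^{-1/r}\int\cE(x-y)\beta_r(y)\chi(i\pa_t)I_j'(\psi_r(y))\,dy.
$$
Then $(L-\Delta)H_r=0$, so $H_r$ is holomorphic for $|z|<d$ by Lemma \ref{hol}. For $|x|>r$ we have $H_r+S_r=\psi_r$.

Fix $x$ with $3r<|x|<d$. For $|y|\le r$ and $\tau>0$,
$$
|\tau x-y|=\tau|x|\Big(1-\frac{2x\cdot y}{\tau|x|^2}+\frac{|y|^2}{\tau^2|x|^2}\Big)^{1/2}.
$$
The right hand side is a single-valued holomorphic function without zeros in the annulus $3r/|x|<|\tau|<d/|x|$. At $\tau=-1$ it equals $-|{-x}-y|$. Therefore $H_r(\tau x)+S_r(\tau x)$ extends holomorphically from positive $\tau$ to the annulus. Since $\cE$ is odd in $|x|$, the extension takes the value $H_r(-x)-S_r(-x)$ at $\tau=-1$.

The relation $Q_r=0$ holds for positive $\tau$, and hence in the whole annulus. Replacing $x$ by $-x$, we conclude that
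$$
Q_r\big(\pi_s[H_r(x)+S_r(x)]\big)=Q_r\big(\pi_s[H_r(x)-S_r(x)]\big)=0.
$$
Subtract these two equalities, multiply by $e^{1/r}$, and let $r\to0$. We have $\pi_sH_r(x)\to\pi_s\psi(x)$, and $e^{1/r}\pi_sS_r(x)\to-\pi_s\cE(x)g_j$ by (\ref{gj}). In the original coordinates, the result is
\begin{equation}\label{lin}
\nabla Q(\pi_s\psi(x))\cdot\sum_{k=0}^\infty\frac{|x-y_j|^{2k}}{(2k)!}\,\pi_sL^kg_j=0.
\end{equation}
This holds for $x$ near $y_j$, and then for all $|x|>a$ by analyticity.

{\it Step iv)} Now let $n\to\infty$ and pass to a subsequence once more. Both (\ref{gj}) and (\ref{lin}) survive the limit, by the convolution argument of Step ii). They extend from the points $y_j$ to the whole layer by continuity, and to all invariant polynomials by linearity. Thus we get a pair $(\psi,Q)$ with $\psi\in\cN_E(u_0)$ which satisfies the conditions defining $\cZ$, and for which
\begin{equation}\label{all}
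I'(\psi(y))\in\cB_m,\qquad
\nabla Q(\pi_s\psi(x))\cdot\sum_{k=0}^\infty\frac{|x-y|^{2k}}{(2k)!}\,\pi_sL^kI'(\psi(y))=0
\end{equation}
for all invariant polynomials $I$ and all $x,y$ in the layer. We shall derive (\ref{P1})--(\ref{P3}) from (\ref{all}) for nearby points $x,y$ of the layer. By analyticity they then hold for all $|x|,|y|>a$, which is the desired contradiction.

Let $I$ be homogeneous of degree $p\ge1$, and put $\rho=I(\psi(y))$. By Euler's identity,
$$
kp\,\rho^k=\psi(y)\cdot(I^k)'(\psi(y))\in\cB_{2m},\qquad k=1,2,\dots
$$
So (\ref{PW}) gives $|\rho(t)|\le e^{2m|{\rm Im}\,t|/k}\sup_\R|\rho|$ for $t\in\C$. Letting $k\to\infty$, we see that $\rho$ is constant by the Liouville theorem. This is (\ref{P1}).

Identity (\ref{P3}) is the second formula in (\ref{all}) with $x=y$.

To prove (\ref{P2}), take $I=|\psi|^2/2$, fix $x$, and put $h(z)=\nabla Q(\pi_s\psi(x))\cdot\pi_s\psi(x+z)$. In the layer we have $L^k\psi=\Delta^k\psi$. Hence (\ref{all}) reads
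\begin{equation}\label{fis}
\sum_{k=0}^\infty\frac{|z|^{2k}}{(2k)!}\,\Delta^kh(z)=0
\end{equation}
for small $z$. If the analytic function $h$ is not zero, its lowest homogeneous Taylor term $h_0\ne0$ also satisfies (\ref{fis}). Consider the Fischer scalar product $\langle p,q\rangle=(p(\pa)q)(0)$ of real polynomials. In this product $\Delta$ is adjoint to multiplication by $|z|^2$. Pairing (\ref{fis}) for $h_0$ with $h_0$, we get
$$
\sum_k\frac{\langle\Delta^kh_0,\Delta^kh_0\rangle}{(2k)!}=0,
$$
which is impossible. So $h=0$, and (\ref{P2}) follows.
\end{proof}

\subsection{Global attraction}
\begin{lemma}\label{equi}
Let $(W,A)$ be admissible, and let $h\in C^1(\R^N)$ be $G$-invariant. Then
\begin{equation}\label{eq}
h'(w)\in W,\qquad h'(e^{tA}w)=e^{tA}h'(w),\qquad w\in W,\quad t\in\R.
\end{equation}
\end{lemma}
\begin{proof}
The first assertion follows from (\ref{pair}), by polynomial approximation in $C^1$ and averaging over $G$. Next, differentiate the identity $h(e^{tA}w)=h(w)$ along $W$. This shows that the orthogonal projection of $h'(e^{tA}w)$ onto $e^{tA}W$ equals $e^{tA}h'(w)$. The vector and its projection have the same length, because $|h'|$ is invariant. So they coincide.
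\end{proof}

Consequently, for $\phi\in H^1(\R^3,W)$ the function $e^{tA}\phi$ solves (\ref{KG}) if and only if
\begin{equation}\label{nep}
-\Delta\phi+m^2\phi+A^2\phi+U'(x,\phi)=0.
\end{equation}
We can now prove the main theorem.

\begin{theorem}\label{main}
Let $G$ be any closed subgroup of $O(N)$. For generic $u\in\cP$, the omega-limit trajectories of finite energy solutions to (\ref{KG}) are exactly the generalized stationary orbits, and every finite energy solution satisfies (\ref{attr}).
\end{theorem}
\begin{proof}
A generalized stationary orbit is quasiperiodic, so it is its own omega-limit trajectory. By Proposition \ref{comp} i), it remains to show that a radiationless solution $\psi$ is such an orbit when $u$ is as in Proposition \ref{gen}. Put
$$
\phi(x)=\psi(x,0),\qquad W={\rm span}\{\phi(x):|x|>1\}.
$$

{\it Step i)} Let $s\in\mathbb Q$, and let $\Gamma_s\subset\R^{2N}$ be the span of the vectors $\pi_s\psi(y)$, $|y|>1$. By (\ref{P2}), the derivative of an $s$-relation in a direction from $\Gamma_s$ is again an $s$-relation. By induction, all derivatives of a relation along $\Gamma_s$ vanish at the point $\pi_s\psi(x)\in\Gamma_s$. Hence {\it every $s$-relation vanishes on the whole of $\Gamma_s$}.

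Time shifts of $\psi$ are radiationless. So (\ref{P1}) shows that $Q(w,w')=I(w')-I(w)$ is an $s$-relation for each invariant $I$. Therefore $w'\in Gw$ for all $(w,w')\in\Gamma_s$. In particular, $\Gamma_s$ is the graph of a linear isometry $T_s:W\to\R^N$, and
\begin{equation}\label{T}
\psi(x,s)=T_s\phi(x)\quad(|x|>1),\qquad T_sw\in Gw\quad(w\in W).
\end{equation}
Choose points $x_i$ such that the $\phi(x_i)$ form a basis of $W$. The formula $T_s\phi(x_i)=\psi(x_i,s)$ defines $T_s$ for all real $s$ as a smooth function with bounded derivatives, and (\ref{T}) persists by continuity. Finally, apply (\ref{P3}) to the linear forms of $w$ which vanish on $W$. This gives $I'(\phi(y))\in W$ for $|y|>1$. This inclusion is itself a system of polynomial relations, so it extends to $I'(w)\in W$ for all $w\in W$.

{\it Step ii)} For $|x|>1$ the equation gives $\ddot T_s\phi=T_s(\Delta-m^2)\phi$. Hence $M=\ddot T_0$ maps $W$ into $W$, and $\ddot T_s=T_sM$. Since $T_s^*T_s=1$, the matrix $J_s=T_s^*\dot T_s$ is skew-symmetric. Also $\dot J_s=\dot T_s^*\dot T_s+M$. Taking the symmetric and skew parts, we find
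$$
\dot T_s^*\dot T_s=-\tfrac12(M+M^*),\qquad\dot J_s=\tfrac12(M-M^*).
$$
As $J_s$ is bounded, it is constant.

Define $Y_s(w,w')=T_sw+\dot T_sw'$ and $K(w,w')=(Mw',w)$ on $W\oplus W$. We have shown that $Y_s^*Y_s$ is independent of $s$, and that $Y_s=Y_0e^{sK}$. So $\ker Y_0$ is invariant under $K$, and the formula $AY_0=Y_0K$ defines an operator $A$ on the range of $Y_0$. Then $Y_s=e^{sA}Y_0$, and $e^{sA}$ preserves lengths. Thus $A$ is skew-symmetric. We extend it by zero to the orthogonal complement. On $W$ we have $e^{sA}=T_s$ and $A^2=M$. Hence $(W,A)$ is admissible, and $\psi=e^{tA}\phi$ for $|x|>1$.

{\it Step iii)} It remains to extend this formula into the ball. Let $P(t)$ be the orthogonal projection onto the orthogonal complement of $W_t=e^{tA}W$. The functions
$$
v=\dot\psi-A\psi,\qquad w=P(t)\psi
$$
vanish for $|x|>1$. With the notation $n(x,\psi)=m^2\psi+U'(x,\psi)$, they satisfy
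\begin{eqnarray*}
\Box v&=&-n'(x,\psi)v+\big[An(x,\psi)-n'(x,\psi)A\psi\big],\\
\Box w&=&2\dot Pv+\big[(\ddot P+2\dot PA)\psi-Pn(x,\psi)\big].
\end{eqnarray*}
Both square brackets vanish when $\psi$ is replaced by a vector of $W_t$. For the first one, differentiate (\ref{eq}) in $t$. For the second, differentiate the identity $P(t)e^{tA}|_W=0$ twice, and use that $W_t$ is invariant under $A^2$ and $n(x,\cdot)$.

Since $\psi-w\in W_t$ and $\psi$ is bounded in the ball, both brackets are $\cO(|w|)$. Lemma \ref{uc} gives $v=w=0$. So $\psi=e^{tA}\phi$ everywhere, and $\phi$ takes values in $W$.
\end{proof}

\section{Rotation invariant equations}\label{s4}
In this section $U_*$ is radial in $x$, and $u$ runs over the closed subspace $\cP^{\rm rad}\subset\cP$ of functions which are radial in $x$.

\subsection{Thin shells}
Let $\cJ$ be the countable algebra over $\mathbb Q$ generated by $1$ and $\cI$. Let $\nabla_T$ denote the gradient along the spheres $|x|={\rm const}$.

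\begin{pro}\label{shell}
For generic $u\in\cP^{\rm rad}$, every radiationless $\psi$ and every $I\in\cJ$, the function $\rho=I(\psi)$ has the following properties.
\\
i) If $|x|=1$ and $\dot\rho(x,t)\ne0$, then $|\nabla_T\rho(x,t)|\le|\dot\rho(x,t)|$.
\\
ii) Let $R=|x|\in(0,1)$ be rational, $\nabla_T\rho(x,t)=0$ and $\dot\rho(x,t)\ne0$. Then
$$
\nabla_T\rho(-x,t+2R)=0,\qquad|\dot\rho(-x,t+2R)|=|\dot\rho(x,t)|.
$$
\end{pro}
\begin{proof}
{\it Step i)} Put $e=(0,0,1)$, $x=(x',x_3)$ and $X=(x,t)$. After a rotation and a time shift, a violation of i) or ii) takes one of the following forms, with a rational $\de>0$.
\medskip

\noindent(a) $R=1$, $X_0=(e,0)$, and $\de\le|\dot\rho(X_0)|\le|\nabla_T\rho(X_0)|-\de$.
\medskip

\noindent(b) $X_0=(-Re,-R)$, $X_1=(Re,R)$, $\nabla_T\rho(X_0)=0$, $|\dot\rho(X_0)|\ge\de$, and
$$
|\nabla_T\rho(X_1)|+\big||\dot\rho(X_1)|-|\dot\rho(X_0)|\big|\ge\de.
$$
Fix the case, together with $I$, $R$, $\de$ and an integer $E$. The set $\cZ$ of $u$ for which some $\psi\in\cN_E(u)$ has this property is closed. As before, we must show that it has no interior points.

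Suppose that $\cZ$ contains a $C^k$-neighbourhood of $u_0$. Increasing $k$, we may assume by Proposition \ref{comp} ii) that the corresponding solutions are uniformly bounded in $C^3$ for $|x|\le2$. Take a radial $\eta\in C_0^\infty(\R^N)$ equal to one near their values there. Take $\beta\in C_0^\infty(0,1)$ with $\beta\ge0$ and $\int\beta=1$, and an integer $M>2k+2$ divisible by $4$. Put
$$
u_\lam=\lam^{-M}b_\lam(x)\,\eta(\psi)\cos(\lam I(\psi)),\qquad b_\lam(x)=\lam^2\beta\big(\lam^2(R-|x|)\big).
$$
Then $u_\lam\to0$ in $C^k$ as $\lam\to\infty$. So for large $\lam$ there is $\psi\in\cN_E(u_0+u_\lam)$ satisfying (a) or (b). We suppress its dependence on $\lam$, and write $U_0=U_*+u_0$. All estimates below refer to the cylinder $\D\times\R$ and are uniform in $\lam$.

{\it Step ii)} We claim that
\begin{equation}\label{dt}
|\pa_t^j\psi|\le C\quad\mbox{for }j<M,\qquad|\pa_t^M\psi|\le C\lam.
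\end{equation}
Write the first formula (\ref{rl}) as $\psi=\cG f$. For $x,y\in\D$, the kernel of $\cG$ is $\de(t-|x-y|)/4\pi t$ plus a function bounded by $C\langle t\rangle^{-3/2}$; see \cite[Section 2.1]{KK10}. Introduce the norms
$$
\Vert f\Vert_1=\sup_t\Vert f(t)\Vert_{L^2(\D)},\qquad
\Vert f\Vert_2=\sup_t\Big\Vert\sup_{|\tau-t|\le1}|f(\cdot,\tau)|\Big\Vert_{L^2(\D)},\qquad
\Vert f\Vert_3=\sup_{\D\times\R}|f|.
$$
For $f$ supported in the cylinder,
\begin{equation}\label{G}
\Vert\pa_t\cG f\Vert_1+\Vert\cG f\Vert_2\le C\Vert f\Vert_1,\qquad
\Vert\cG f\Vert_3\le C\Vert f\Vert_2,\qquad
\Vert\cG(b_\lam f)\Vert_3\le C\Vert f\Vert_3.
\end{equation}
The first bound follows from (\ref{decay}) and the Sobolev inequality in $t$. The other two follow from the form of the kernel, since $|x|^{-1}\in L^2_{\rm loc}$ and $\int b_\lam(y)|x-y|^{-1}dy\le C$.

Let $1\le j\le M$, and suppose that the time derivatives of order less than $j$ are bounded. We have $w:=\pa_t^j\psi=\cG f+\cG g$, where $f=-\pa_t^jU_0'(x,\psi)$ and $g=-\pa_t^ju_\lam'(x,\psi)$. The chain rule gives
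$$
|f|\le C(1+|w|),\qquad|g|\le Cb_\lam\big(\lam^{j+1-M}+\lam^{2-M}|w|\big).
$$
Put $\mu=1+\Vert\cG g\Vert_3$. Since $f$ is the time derivative of a bounded function, (\ref{G}) gives $\Vert w\Vert_1\le C\mu$. Two more applications of (\ref{G}) give $\Vert w\Vert_2\le C\mu$, and then
$$
\Vert w\Vert_3\le C\mu\le C\big(1+\lam^{j+1-M}+\lam^{2-M}\Vert w\Vert_3\big).
$$
The left hand side is finite by Proposition \ref{comp} ii), so the last term can be absorbed. This proves (\ref{dt}).

Now put $v=(1-\chi(i\pa_t))\pa_t^M\psi$, where $\chi\in C_0^\infty(\R)$ equals one near $[-m,m]$. By Lemma \ref{spec}, $v$ is supported in the cylinder. The difference $\pa_t^M\psi-v$ is bounded in $C^2$. Differentiating (\ref{KG}) $M$ times in $t$ and using (\ref{dt}), we obtain
\begin{equation}\label{v}
(\Box+V)v=\lam b_\lam\,\dot\rho^M\sin(\lam\rho)\,I'(\psi)+\cO(1+b_\lam),\qquad|v|\le C\lam.
\end{equation}
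Here the matrix $V=m^2+U_0''(x,\psi)$ is bounded in $C^1$.

{\it Step iii)} We construct a smooth matrix function $z$ with compact support such that
\begin{equation}\label{z}
\int_{\D\times\R}(1+b_\lam)|z|\,dX\le C\lam^{-3/2},\qquad
\int_{\D\times\R}|\Box z+zV|\,dX\le C\lam^{-2}.
\end{equation}
Let $\om=\dot\rho(X_0)$, so that $\de\le|\om|\le C$. In both cases the phase is $\Phi=-\om\theta+i\theta^2$, with a suitable complex function $\theta$.

In case (a), let $\xi=-\nabla_{x'}\rho(X_0)/\om$. Then $|\xi|\ge1+c$. Define $\kappa$ by $\kappa^2=|\xi|^2-1$ and $\om\kappa>0$, and put
$$
\theta=t-\xi\cdot x'+i\kappa(x_3-1).
$$
Every entire function of $\theta$ solves the wave equation. Moreover,
$$
{\rm Im}\,\Phi=\om\kappa(1-x_3)-\kappa^2(1-x_3)^2+(t-\xi\cdot x')^2 .
$$
In $\D$ we have $1-x_3\ge|x-e|^2/2$ and $1-x_3\ge1-|x|$. Hence ${\rm Im}\,\Phi\ge c(|X-X_0|^2+1-|x|)$ in the part of the cylinder near $X_0$. Let $z$ be $e^{i\lam\Phi}$ times a fixed cutoff with small support, equal to one near $X_0$. In the cylinder, $\Box z$ is exponentially small and $\int|z|\le C\lam^{-5/2}$. So (\ref{z}) holds.

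In case (b) we use a Gaussian beam along the ray $x=te$, built from Bateman's solution; cf. \cite{KP}. Put
$$
p=t+x_3,\qquad\theta=t-x_3-\frac{|x'|^2}{p-i\om},\qquad z_0=\frac{e^{i\lam\Phi}}{p-i\om}.
$$
Direct differentiation gives $\Box z_0=0$. Let $d=|x'|+|t-x_3|$. For small $d$ and bounded $p$ we have ${\rm Im}\,\Phi\ge cd^2$. Define
$$
P(p)=1+\frac1{4i\lam\om}\int_0^pV\Big(\frac{qe}2,\frac q2\Big)dq .
$$
Then $\Box(Pz_0)=4i\lam(-\om+2i\theta)\,(dP/dp)\,z_0$, and therefore
$$
\Box(Pz_0)+Pz_0V=\cO(d+\lam^{-1})|z_0|.
$$
Let $z$ be $Pz_0$ times a fixed cutoff to a thin neighbourhood of the segment $x=te$, $|t|\le1$, equal to one near this segment. Then (\ref{z}) holds again.

{\it Step iv)} Multiply (\ref{v}) by $z$ and integrate by parts. By (\ref{z}),
\begin{equation}\label{zero}
\lam^{3/2}\int b_\lam\,\dot\rho^M\sin(\lam\rho)\,z\,I'(\psi)\,dX\to0,\qquad\lam\to\infty.
\end{equation}
The shell has thickness $\lam^{-2}$. So we may replace $b_\lam\,dX$ by the surface measure on $\Sigma=\{|x|=R\}\times\R$. On $\Sigma$, the function $z$ is concentrated at $X_0$ in case (a), and at $X_0$ and $X_1$ in case (b). Near these points ${\rm Im}\,\Phi\ge c|X-X_i|^2$, and $\Phi(X_i)=0$.

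Write the sine as a difference of two exponentials. The resulting phases are $\Phi\pm\rho$. The differentials along $\Sigma$ are
$$
d\Phi(X_0)=-d\rho(X_0),\qquad d\Phi(X_1)=-\om\,dt.
$$
Thus $\Phi+\rho$ is stationary at $X_0$. By (a) and (b), the differential of $\Phi-\rho$ at $X_0$ and those of $\Phi\pm\rho$ at $X_1$ are real and bounded away from zero.

Rescale local coordinates on $\Sigma$ at $X_i$ by $\lam^{1/2}$. Pass to a subsequence along which the amplitudes and the Hessians of the phases at $X_i$ converge. The nonstationary terms in (\ref{zero}) tend to zero by the Riemann-Lebesgue lemma. The stationary term, divided by $e^{i\lam\rho(X_0)}$, converges to a nonzero multiple of
$$
\lim\big[\om^MI'(\psi(X_0))\big]\int_{\R^3}e^{iq(Y)}dY,
$$
where $q$ is a quadratic form with positive definite imaginary part. Such a Gaussian integral is never zero. Also $|I'(\psi(X_0))|\ge c$, because $|\dot\rho(X_0)|\ge\de$. This contradicts (\ref{zero}).
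\end{proof}

\subsection{Global attraction}
\begin{theorem}\label{rot}
Let $U_*$ be radial in $x$, and let $\g$ be abelian. Then for generic $u\in\cP^{\rm rad}$, every omega-limit trajectory of every finite energy solution to (\ref{KG}) is a stationary $G$-orbit. In particular, for finite $G$ it is a stationary state.
\end{theorem}
\begin{proof}
{\it Step i)} Let $u$ be as in Proposition \ref{shell}, let $\psi$ be radiationless, and let $\rho=I(\psi)$ with $I\in\cJ$. We show that
\begin{equation}\label{sph}
\dot\rho(x,t)=0,\qquad|x|=1,\quad t\in\R.
\end{equation}
Suppose not. By Sard's theorem, the restriction of $\rho$ to $S^2\times\R$ takes a regular value $c$ at a point where $\dot\rho\ne0$. Let $\Gamma$ be the component of the level set through this point. The subset of $\Gamma$ where $\dot\rho\ne0$ is open. It is also closed, since $|\nabla_T\rho|\le|\dot\rho|$ on its closure and $c$ is regular. So $\dot\rho\ne0$ on $\Gamma$, and $\Gamma$ is locally a graph over $S^2$ with slope at most one. Since $\Gamma$ is closed, smooth paths lift to it, and it covers $S^2$. As $S^2$ is simply connected, $\Gamma$ is the graph of a smooth function.

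By the implicit function theorem, for $R$ close to $1$ there is a nearby graph $t=\tau_R(x)$ over the sphere $|x|=R$ on which $\rho=c$ and $|\dot\rho|\ge\gamma>0$. At a maximum point $x_R$ of $\tau_R$ we have $\nabla_T\rho(x_R,t_R)=0$, where $t_R=\tau_R(x_R)$.

Let $R<1$ be rational. Apply Proposition \ref{shell} ii) to $I$ and to $(I+l)^2$, where the integer $l$ exceeds the supremum of $|\rho|$ on the cylinder. It follows that $\rho$ is preserved along with $|\dot\rho|$. By iteration,
\begin{equation}\label{orb}
\rho(x_R,t_R+4Rn)=c,\qquad|\dot\rho(x_R,t_R+4Rn)|\ge\gamma,\qquad n=0,1,\dots
\end{equation}
Since $\ddot\rho$ is bounded, there is $h>0$ independent of $R$ and $n$ such that
$$
|\rho(x_R,t_R+4Rn+\tau)-c|\ge\gamma h/2,\qquad h\le\tau\le2h.
$$
The points $(x_R,t_R)$ form an infinite bounded set. Given $\ve<h/4$, choose rational $R<R'$ with $|x_R-x_{R'}|+|t_R-t_{R'}|<\ve$. For some $n$ the number $\tau=t_{R'}-t_R+4(R'-R)n$ lies in $[h,2h]$. Then (\ref{orb}) for $R'$ and the bound on $\nabla\rho$ give $\gamma h/2\le C\ve$. This is false for small $\ve$, so (\ref{sph}) holds.

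{\it Step ii)} Let now $U$ be any potential of our class which vanishes for $|x|\ge a$, where $a\le1$. Suppose that all invariants of a radiationless solution $\psi$ are independent of $t$ on one sphere $|x|=R>a$. We claim that $\psi$ is a stationary $G$-orbit.

By Lemmas \ref{spec} and \ref{ab}, there is $B\in\g$ such that $v=\dot\psi-B\psi$ vanishes on this sphere. For $|x|>R$ the time spectrum of $\psi$ lies in $[-m,m]$, so all time derivatives of $\psi$ are bounded in $H^1(|x|>R)$. Hence $v$ is a finite energy solution of $\ddot v=-Hv$, where $H=-\Delta+m^2$ in $|x|>R$ with the Dirichlet condition. Write $v=e^{it\sqrt H}v_++e^{-it\sqrt H}v_-$. Since $H\ge m^2$, the spectral inclusion gives $v_\pm\in\ker(H-m^2)=0$.

Thus $v=0$ for $|x|>R$. By the $G$-invariance, $\Box v=-(m^2+U''(x,\psi))v$ in the whole space. Lemma \ref{uc} gives $v=0$, which proves the claim.

{\it Step iii)} Fix $I\in\cI$ and an integer $E$. Let $\cZ\subset\cP^{\rm rad}$ be the closed set of $u$ such that $|\pa_tI(\psi)|\ge1/E$ at the point $(2e,0)$ for some $\psi\in\cN_E(u)$. Suppose that $\cZ$ has interior points. Then it has an interior point $u_0$ for which $U_*+u_0$ vanishes when $|x|\ge a$, with $a<1$.

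Approximate $u_0$ by potentials $u_n\in\cZ$ as in Proposition \ref{shell}. The corresponding solutions have a limit point $\psi\in\cN_E(u_0)$, which satisfies (\ref{sph}) for all invariants. By Step ii) with $R=1$, it is a stationary $G$-orbit. This contradicts the inequality at $(2e,0)$.

So all the sets $\cZ$ are nowhere dense. By rotations and time shifts, for generic $u$ the invariants of each radiationless solution are independent of $t$ on the sphere $|x|=2$. It remains to apply Step ii) with $a=1$ and $R=2$, and Proposition \ref{comp} i).
\end{proof}

\section{Application to the conjecture on attractors}\label{s5}
We return to the space $\cP$, and show that every admissible pair occurs in a way which is stable under perturbation of the equation.

\begin{theorem}\label{real}
Let $(W,A)$ be admissible. There exist $\de>0$ and a nonempty open set of $u\in\cP$ for which (\ref{KG}) has a finite energy solution $e^{t\de A}\phi(x)$ such that the values of $\phi$ span $W$.
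\end{theorem}
\begin{proof}
{\it Step i)} Let $n=\dim W$ and $2l+1\ge n$. There is a radial $V\in C_0^\infty(|x|<1)$ such that the kernel of $H=-\Delta+m^2+V$ has an orthonormal basis
$$
\varphi_i(x)=f(|x|)Y_i(x/|x|),\qquad i=1,\dots,2l+1,
$$
where the $Y_i$ are real spherical harmonics of degree $l$. Indeed, deepen a radial well until the lowest eigenvalue with angular momentum $l$ is zero. Finitely many other angular momenta may also have the eigenvalue zero. The squares of all these radial eigenfunctions vanish at the origin to different orders, so they are linearly independent in $\D$. By first order perturbation theory and the implicit function theorem, a small radial change of $V$ removes the unwanted zero eigenvalues and keeps the chosen one.

The products $Y_iY_j$ with $i\le j$ are linearly independent. This is the transversality property of the sphere used in \cite{CdV}, and we recall the proof. The span of the products is rotation invariant. It contains the square of the Legendre polynomial $P_l$, whose expansion in $P_0,P_2,\dots,P_{2l}$ has positive coefficients \cite[Section 6.8]{AAR}. So the span has dimension at least $\sum_{j=0}^l(4j+1)=(l+1)(2l+1)$, which is the number of products.

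{\it Step ii)} Let $\rho_0=\varphi_1^2+\dots+\varphi_n^2$. Take a radial $\chi\in C_0^\infty(|x|<1)$ with $\chi\ge0$ and $\chi f\ne0$. For $\phi_0=\sum_ic_i\varphi_i$ with $c_i\in W$, put
$$
J(\phi_0)=\int\chi(x)\big(|\phi_0(x)|^2-\rho_0(x)\big)^2dx.
$$
By Step i), $J(\phi_0)=0$ if and only if $c_1,\dots,c_n$ form an orthonormal basis of $W$ and the other $c_i$ vanish. This zero set $Z$ is nonempty and compact, and lies in the interior of the ball $K=\{\phi_0:\sum|c_i|^2\le n+1\}$.

Choose $u^\de\in\cP$ such that, for $\psi$ in a large fixed ball,
$$
U_*+u^\de=\tfrac12V(x)|\psi|^2+\de\chi(x)\big(|\psi|^2-\rho_0(x)\big)^2 .
$$
Let $\Vert u-u^\de\Vert_{C^3}<\de^2$. By Lemma \ref{equi}, equation (\ref{nep}) with $A$ replaced by $\de A$ is the Euler-Lagrange equation of the functional
$$
S(\phi)=\int\Big[\tfrac12|\nabla\phi|^2+\tfrac12m^2|\phi|^2-\tfrac12\de^2|A\phi|^2+U(x,\phi)\Big]dx,\qquad\phi\in H^2(\R^3,W).
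$$
Near $K$ this equation has the form $H\phi=\cO(\de)$, where the right hand side is a $C^1$ map from $H^2$ to $L^2$ whose derivative is also $\cO(\de)$.

Write $\phi=\phi_0+\phi_1$, with $\phi_0\in K$ and $\phi_1$ orthogonal to all the $\varphi_i$. For small $\de$, the contraction principle solves the component of the equation orthogonal to the $\varphi_i$. It yields a $C^1$ function $\phi_1(\phi_0)=\cO(\de)$ in $H^2$. The critical points of the reduced functional
$$
S(\phi_0+\phi_1(\phi_0))=\de J(\phi_0)+\cO(\de^2)
$$
give solutions of the full equation. For small $\de$, its minimum over $K$ is attained near $Z$, uniformly in $u$. The minimum point is therefore critical, and its coefficients $c_i=\int\phi\varphi_i\,dx$ span $W$. Hence the values of $\phi$ span $W$.
\end{proof}

\begin{cor}\label{crit}
If there are no hidden pairs, then (\ref{conj}) holds for generic $u\in\cP$. If there is a hidden pair, then (\ref{conj}) fails for all $u$ in a nonempty open subset of $\cP$.
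\end{cor}
\begin{proof}
The first assertion follows from Theorem \ref{main}. For the second, take the solution from Theorem \ref{real}. It is its own omega-limit trajectory. If it were equal to $e^{tB}\phi$ with $B\in\g$, then $e^{tA}=e^{tB/\de}$ on $W$, and the pair would not be hidden.
\end{proof}

Some hidden pairs have a trivial origin. For example, an $SU(n)$-invariant potential on $\C^n$, $n\ge2$, is automatically $O(2n)$-invariant. The last part of the next proposition gives a pair which has no such explanation.

\begin{pro}\label{ex}
i) There are no hidden pairs if $\g$ is abelian.
\\
ii) There are no hidden pairs if $G$ consists of all orthogonal matrices commuting with a given family of symmetric matrices. This includes $O(n)$ acting on $(\R^n)^k$ with $k\ge1$, and $U(n)$ acting on $(\C^n)^k$ with $k\ge2$.
\\
iii) Let $SU(2)\times U(1)\times U(1)$ act on $\C^2\oplus\C^2$ by $(z_1,z_2)\mapsto(e^{i\alpha}gz_1,e^{i\beta}gz_2)$. There is a hidden pair $(W,A)$ such that $e^{\pi A/4}|_W$ is not the restriction of any orthogonal map which preserves all the invariants.
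\end{pro}
\begin{proof}
i) Apply Lemma \ref{ab} to the function $e^{tA}w$, $w\in W$.

ii) Let $(W,A)$ be admissible, and let $S$ belong to the family. By (\ref{eq}) for the invariant $Sw\cdot w$, we have $SW\subset W$ and $Se^{tA}=e^{tA}S$ on $W$. Hence $W+AW$ is invariant under $A$ and $S$, and they commute on it. Let $B$ equal $A$ on $W+AW$ and zero on the orthogonal complement. Then $B$ commutes with every $S$, so $B\in\g$. Also $e^{tB}=e^{tA}$ on $W$.

In the two examples, take the real symmetric or Hermitian $k\times k$ matrices acting on the index of the vectors. For $k\ge2$ the Hermitian matrices generate all complex matrices as a real algebra.

iii) Let $W=\{z_1=(w,0),\ z_2=0:\ w\in\C\}$. It is the set of vectors fixed by the subgroup $g={\rm diag}(e^{-i\alpha},e^{i\alpha})$ with arbitrary $\alpha,\beta$. So the gradients of invariants map $W$ into $W$. Let $A$ vanish on the second doublet, and act on the first by $A(w_1,w_2)=(-\overline w_2,\overline w_1)$. This real linear map is skew-symmetric, $A^2=-1$ on $W$, and
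$$
e^{tA}(w,0)=(w\cos t,\ \overline w\sin t).
$$
The pair is admissible, because $SU(2)$ acts transitively on spheres in $\C^2$.

An orthogonal map preserving the invariants $|z_1|^2$ and $|z_2|^2$ has the form $(g_1,g_2)$. Suppose that it also preserves $|z_1^*z_2|^2$. Then $g_1W$ is the Hermitian orthogonal complement of the vector $g_2(0,1)$, which is a complex line. But $e^{\pi A/4}W=\{(w,\overline w)\}$ is not a complex line.
\end{proof}

Thus, for an open set of equations with the symmetry in iii), there are time-periodic finite energy solutions
$$
z_1(x,t)=\big(\phi(x)\cos\om t,\ \overline{\phi(x)}\sin\om t\big),\qquad z_2=0,
$$
which are not asymptotic to any stationary $G$-orbit.

\appendix
\section{Appendix: Unique continuation}\label{aA}
The following lemma is a simple case of known results for the wave operator; see \cite{Ruiz}. We include the short proof.

\begin{lemma}\label{uc}
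Let $Z(x,t)$ be a smooth vector function on $\R^4$ which vanishes for $|x|>R$. If $Z$ and $\dot Z$ are bounded and $|\Box Z|\le C_0|Z|$, then $Z=0$.
\end{lemma}
\begin{proof}
We have $e^{\tau x_1}\Box e^{-\tau x_1}=\Box-\tau^2+2\tau\pa_1$. The imaginary part of its symbol is $2\tau\xi_1$. For $f\in C_0^\infty(\R^4)$ supported in $|x|\le R$, the Plancherel identity and the Poincar\'e inequality give
$$
\Vert e^{\tau x_1}\Box f\Vert_{L^2}\ge2\tau\Vert\pa_1(e^{\tau x_1}f)\Vert_{L^2}\ge\frac\tau R\Vert e^{\tau x_1}f\Vert_{L^2}.
$$
Take $\tau=R(C_0+1)$ and $f=\vartheta(t/T)Z$, where $\vartheta\in C_0^\infty(\R)$ equals one on $[-1,1]$. The terms of $\Box f$ containing derivatives of $\vartheta$ are $\cO(1/T)$ on a set of measure $\cO(T)$. Hence $\Vert f\Vert_{L^2}\le CT^{-1/2}$. Letting $T\to\infty$, we get $Z=0$.
\end{proof}

\section{Appendix: Abelian groups}\label{aB}
\begin{lemma}\label{ab}
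Let $\g$ be abelian, and let $X$ be a connected real analytic manifold. Let $\psi(x,t)\in\R^N$ define a real analytic map from $X$ to $\cB_\nu$, and suppose that $\psi(x,t)\in G\psi(x,0)$ for all $x,t$. Then $\psi(x,t)=e^{tB}\psi(x,0)$ for some $B\in\g$.
\end{lemma}
\begin{proof}
The identity component $G_0$ is a torus, and $\psi(x,t)\in G_0\psi(x,0)$ by continuity. Write $\R^N=\R^{N_0}\oplus\C^k$, where $G_0$ acts trivially on $\R^{N_0}$ and by characters on the complex coordinates $z_j$. The component of $\psi$ in $\R^{N_0}$ and the moduli $|z_j(x,t)|$ are independent of $t$.

Suppose that $z_j(x,0)\ne0$. Then $z_j(x,t)\overline{z_j(x,\bar t)}$ is a nonzero constant for $t\in\C$. So $z_j(x,\cdot)$ is an entire function of exponential type without zeros. By Hadamard's theorem, $z_j(x,t)=e^{i\om_j(x)t}z_j(x,0)$ with real $\om_j(x)$. The frequency is locally constant, since $z_j(x,\cdot)$ is continuous in the supremum norm. By analyticity, $\dot z_j=i\om_jz_j$ on all of $X$ with a constant $\om_j$.

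Discard the coordinates $z_j$ which vanish identically, and choose a point of $X$ where the remaining ones are nonzero. The hypothesis at this point shows that the one-parameter group $(e^{i\om_jt})_j$ lies in the image of $G_0$ under the corresponding characters. Its generator is therefore the image of some $B\in\g$, and this $B$ has the required property.
\end{proof}

\end{document}
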